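# Furstenberg entropy spectra of semisimple Lie groups: reduction to rank one and Gaussian realisation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the Furstenberg entropy spectrum of every semisimple Lie group with no factor $Sp(p,q)$, $p<q$, or $F_{4(-20)}$, and of its lattices with Furstenberg measures. The realising actions come from a log-correlated Gaussian field. For the remaining groups we reduce the problem to rank one, where the spectrum has a gap at the bottom and an interval at the top.

## 1. Introduction

Let $\mu$ be a probability measure on a locally compact group $S$. A probability measure $\nu$ on an $S$-space $X$ is *stationary* if $\mu*\nu=\nu$. Its failure to be invariant is measured by the entropy of Furstenberg [Fu],
$$h_\mu(X,\nu)=\int_S\int_X\log\frac{dg\nu}{d\nu}\,d(g\nu)\,d\mu(g).$$
The *entropy spectrum* $\mathrm{EntSp}(S,\mu)$ is the set of entropies of ergodic stationary systems. Its largest element is the entropy of the Poisson boundary.

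For semisimple Lie groups, the study of this set goes back to Nevo and Zimmer [NZ1, NZ2]. Brieussel and Zheng [BZ] refined their structure theory and confined the spectrum to an explicit finite union of intervals. They showed that these intervals are filled for $SL(d,\mathbb R)$, when $\mu$ has bounded density and compact support, and for discretisations of such measures on lattices. They asked what happens for other simple groups.

In this article we determine exactly the groups for which their intervals are always filled (Theorem 1.4). We impose no condition on the density, support or moments of $\mu$ beyond the following.

**Definition 1.1.** Let $G$ be a connected semisimple real Lie group with finite centre, and $P$ a minimal parabolic subgroup. We call $(S,\mu)$ a *Furstenberg pair* for $G$ if the support of $\mu$ generates $S$ as a semigroup, the Poisson boundary has finite entropy, and one of the following holds:

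- $S=G$ and some convolution power of $\mu$ is absolutely continuous;
- $S$ is a lattice in $G$ and the Poisson boundary is $(G/P,\nu_P)$, with $\nu_P$ in the Lebesgue class.

In the first case the Poisson boundary also has this form [Fu].

### 1.1 Reduction to rank one

Let $\Delta$ be the set of simple restricted roots. For $I\subseteq\Delta$, let $P_I\supseteq P$ be the standard parabolic subgroup and $h_I$ the entropy of the boundary $G/P_I$. Let $I^\circ$ be the set of roots of $I$ that are orthogonal to all other roots of $I$, and put $\mathsf f(I)=I\setminus I^\circ$. The root spaces $\mathfrak g_{\pm\alpha}$ of a simple root generate a simple Lie algebra $\mathfrak l_\alpha$ of real rank one.

For a simple Lie algebra $\mathfrak l$ of real rank one, let $\Theta(\mathfrak l)\subseteq[0,1]$ be the spectrum of a Furstenberg pair for its adjoint group, divided by its largest element.

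**Theorem 1.2.** *The set $\Theta(\mathfrak l)$ depends only on $\mathfrak l$. For every $G$ and every Furstenberg pair for $G$,*
$$\mathrm{EntSp}(S,\mu)=\bigcup_{I\subseteq\Delta}\Big\{h_I+\sum_{\alpha\in I^\circ}\theta_\alpha\,(h_{I\setminus\{\alpha\}}-h_I)\ :\ \theta_\alpha\in\Theta(\mathfrak l_\alpha)\Big\}.$$

### 1.2 Realisation in rank one and its consequences

**Theorem 1.3.**

1. *If $\mathfrak l=\mathfrak{so}(n,1)$ or $\mathfrak{su}(n,1)$, $n\ge2$, then $\Theta(\mathfrak l)=[0,1]$.*
2. *If $\mathfrak l=\mathfrak{sp}(n,1)$, $n\geq2$, or $\mathfrak l=\mathfrak f_{4(-20)}$, there is $\theta_0<1$ such that*
$$\{0\}\cup[\theta_0,1]\subseteq\Theta(\mathfrak l)\subseteq\{0\}\cup[c,1].$$
*Here $c=8n/(2n+1)^2$ in the first case and $c=96/121$ in the second.*

Together these give our main result.

**Theorem 1.4.** *Suppose that no simple factor of $G$ is locally isomorphic to $Sp(p,q)$ with $1\le p<q$, or to $F_{4(-20)}$. Then every Furstenberg pair for $G$ satisfies*
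$$\mathrm{EntSp}(S,\mu)=\bigcup_{I\subseteq\Delta}\,[h_I,\ h_{\mathsf f(I)}].\tag{1.1}$$
*If $G$ has such a factor, then (1.1) fails for some Furstenberg pair $(G,\mu)$ in which $\mu$ has bounded density and compact support.*

Formula (1.1) thus holds for all split groups, all complex groups, all $SO(p,q)$ and all $SU(p,q)$. For every noncompact $G$, Theorems 1.2 and 1.3 show that the spectrum contains a nondegenerate interval ending at its maximum.

In rank one our constructions do not need the harmonic measure to be in the Lebesgue class. Write $h(\Gamma)$ for the asymptotic entropy of the $\mu$-random walk on a countable group $\Gamma$. We call $\mu$ *generating* if its support generates $\Gamma$ as a semigroup.

**Theorem 1.5.** *Let $\Gamma$ be a non-elementary discrete group of isometries of a real or complex hyperbolic space. Let $\mu$ be generating, with finite first moment for the hyperbolic distance. Then $\mathrm{EntSp}(\Gamma,\mu)=[0,h(\Gamma)]$.*

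This covers, for instance, simple random walks on fundamental groups of closed hyperbolic manifolds.

**Theorem 1.6.** *Let $\Gamma$ be a torsion-free non-elementary hyperbolic group, and let $\mu$ be generating with finite first moment. Then $\mathrm{EntSp}(\Gamma,\mu)\supseteq[h(\Gamma)-\epsilon,h(\Gamma)]$ for some $\epsilon>0$.*

Full spectrum was known for free groups [Bo, HY, BZ]. For hyperbolic groups, Dodds [Do] obtained infinitely many entropy values. The realisation arguments of [Bo, HY, BZ] use continuity of entropy along families of Poisson bundles; see [BO] for a recent continuity criterion.

For Theorems 1.3(1) and 1.5 we instead compute the entropy of an explicit system. We add a multiple of a Busemann function to a Gaussian field on hyperbolic space. The covariance is the kernel of Faraut and Harzallah [FH], and the reference measure defines a nonsingular Gaussian action in the sense of Arano, Isono and Marrakchi [AIM]. The stationary measure is absolutely continuous with respect to it throughout the subcritical phase of Kahane's multiplicative chaos [Kah]. This phase accounts for every entropy value below the maximum.

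For Theorem 1.6 we use the intersectional invariant random subgroups of Hartman and Yadin [HY]. We observe that their entropy is concave in the percolation parameter.

**Remark 1.7.** We do not determine $\Theta(\mathfrak l)$ exactly in Theorem 1.3(2), and we do not know whether $\Theta(\mathfrak l)\setminus\{0\}$ is an interval. By Theorem 1.2, this is all that is missing for arbitrary $G$. The existence of a gap above $0$ is due to Nevo [Ne]. We do not treat higher rank lattices with singular harmonic measure.

### 1.3 Organisation of the article

Section 2 contains preliminaries. Part I (Sections 3 and 4) attaches a character of $P$ to each ergodic system and proves Theorem 1.2. Part II (Section 5) constructs the Gaussian systems. Part III (Sections 6 and 7) treats hyperbolic groups and the Kazhdan case, and concludes the proof of Theorem 1.4.

## 2. Preliminaries

### 2.1 Stationary systems

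All spaces are standard Borel. In this subsection $(S,\mu)$ is a Furstenberg pair, or a countable group with a generating measure of finite Shannon entropy. The random walk is $\omega_n=g_1\cdots g_n$, and $b$ denotes its image in the Poisson boundary.

Stationary measures on $X$ are exactly the barycentres of equivariant families $(\lambda_b)$ of probability measures indexed by the Poisson boundary [BS, Theorem 2.16]. We write $\mathbf P$ for the law of $(\omega,x)$, where $x$ has law $\lambda_b$ given $\omega$. The ergodic components of a stationary measure have the same Radon–Nikodym cocycle as the measure itself, so they are stationary.

**Lemma 2.1.** *Let $\nu$ be stationary, and let $\gamma$ be a quasi-invariant probability measure with $\nu\ll\gamma$. Then $\frac1n\log\frac{d\omega_n\gamma}{d\gamma}(x)$ converges in $\mathbf P$-probability to the entropy of the ergodic component of $x$. In particular, a constant limit belongs to $\mathrm{EntSp}(S,\mu)$.*

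*Proof.* The map $(\omega,x)\mapsto((g_1^{-1}\omega_{n+1})_n,g_1^{-1}x)$ preserves $\mathbf P$, and is ergodic when $\nu$ is [BZ, §5.1]. The function $\log\frac{dg_1\nu}{d\nu}(x)$ is integrable with mean $h_\mu(X,\nu)$, and its Birkhoff sums are $\log\frac{d\omega_n\nu}{d\nu}(x)$. This proves the case $\gamma=\nu$.

In general put $\phi=d\nu/d\gamma$. The two logarithmic derivatives differ by $\log\phi(\omega_n^{-1}x)-\log\phi(x)$. This sequence is tight, because $x$ and $\omega_n^{-1}x$ both have law $\nu$. ∎

### 2.2 Parabolic subgroups and the symmetric space

Write $G=KAN$ and $P=MAN$. Let $\mathfrak a^+$ be the closed positive chamber, $\kappa:G\to\mathfrak a^+$ the Cartan projection, and $o=eK\in G/K$. Let $m_K$ be the Haar probability measure of $K$. Let $m$ and $m_I$ be its images in $G/P$ and $G/P_I$.

Let $\chi_I\in\mathfrak a^*$ be the sum, with multiplicities, of the positive roots outside the span of $I$. It extends to the character
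$$\chi_I(q)=\log\frac{dqm_I}{dm_I}(eP_I),\qquad q\in P_I.$$
It vanishes on the coroots $H_\beta$ for $\beta\in I$, and the forms $\chi_{\Delta\setminus\{\alpha\}}$ are a basis of $\mathfrak a^*$. With $Q_\alpha=\dim\mathfrak g_\alpha+2\dim\mathfrak g_{2\alpha}$, we have
$$\chi_{I\setminus\{\alpha\}}=\chi_I+Q_\alpha\alpha\quad(\alpha\in I^\circ),\qquad \chi_{\mathsf f(I)}=\chi_I+\sum_{\alpha\in I^\circ}Q_\alpha\alpha.\tag{2.1}$$

The function $\log\frac{dgm}{dm}(b)$ is Lipschitz in $go$, uniformly in $b$. The same holds for $m_I$.

For $b=kP$ with $k\in K$, and $H\in\mathfrak a^+$, put $r_b(H)=k\exp(H)o$. If $p$ ranges over a compact subset of $P$, the elements $\exp(-H)p\exp(H)$, $H\in\mathfrak a^+$, remain bounded. Writing $gk=k'p$, we obtain for each $g\in G$
$$\sup_{b,H}\ d\big(g\,r_b(H),\,r_{gb}(H)\big)<\infty.\tag{2.2}$$

**Lemma 2.2.** *Let $b'$ be a random point of $G/P$ with law $\nu\ll m$. The random variables $d\big(go,r_{gb'}(\kappa(g))\big)$, $g\in G$, form a tight family.*

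*Proof.* Let $\bar N$ be the unipotent group opposite to $N$. Given $\epsilon>0$, choose a compact $\Omega\subset\bar N$ with $\nu(k^{-1}\Omega P)>1-\epsilon$ for all $k\in K$. This is possible since $\nu\ll m$ and $m$ is $K$-invariant.

Write $g=k_1ak_2$ with $a=\exp\kappa(g)$, and suppose that $k_2b'=\bar nP$ with $\bar n\in\Omega$. The element $a\bar na^{-1}$ is bounded independently of $g$, so it equals $k'p$ with $k'\in K$ and $p\in P$ bounded. Then $gb'=k_1k'P$ and $k_1a\bar n=k_1k'a(a^{-1}pa)$. Hence the distance in question is at most $d(o,\bar no)+d(o,a^{-1}pao)$, which is bounded in terms of $\Omega$. ∎

### 2.3 The structure theorem

When $S=G$, equivariant families have the form $\lambda_{gP}=g\lambda$ with $\lambda$ a $P$-invariant probability measure. This correspondence respects ergodicity and ergodic decomposition [Fu]. The measure $m_K*\lambda$ is stationary for every bi-$K$-invariant step distribution. We use the following refinement of [NZ2].

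**Theorem 2.3** ([BZ, Theorem 1.3]). *Let $\lambda$ be an ergodic $P$-invariant probability measure on a $G$-space $X$. There are $I\subseteq\Delta$ and a $G$-map $(X,m_K*\lambda)\to G/P_I$ such that $\lambda$ is invariant under $P_{\mathsf f(I)}$.*

If $m_K*\lambda$ is $G$-invariant, it equals $\lambda$, and one takes $I=\Delta$.

---

**Part I: Reduction to rank one**

## 3. The entropy character

Characters of $P$ already enter the entropy computations of Nevo and Zimmer [NZ1]. We need a formulation that covers lattices and makes no moment assumption.

### 3.1 Definition

Let $S$ be $G$ or a lattice, and let $(\lambda_b)_{b\in G/P}$ be an $S$-equivariant family on $X$. For $g\in G$, put $\nu_g=\int\lambda_b\,d(gm)(b)$. Disintegrate
$$J=\int\delta_b\otimes\lambda_b\,dm(b)=\int\sigma_x\otimes\delta_x\,d\nu_e(x),$$
and define
$$u_x(g)=\int\frac{dgm}{dm}\,d\sigma_x.$$
This is a version of $d\nu_g/d\nu_e$, and $\nu_g=g\nu_e$ for $g\in S$. We also regard $u_x$ as a function on $G/K$. It is positive and harmonic, $u_x(o)=1$, and $\log u_x$ is Lipschitz uniformly in $x$.

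Suppose now that $S=G$ and $\lambda_{gP}=g\lambda$. For each $g$ and almost every $x$, the measure $\sigma_{gx}$ is proportional to $\frac{dm}{dgm}\,g\sigma_x$. By [Zi, Proposition B.5], we may assume that this holds everywhere on a $G$-invariant conull set. Such a set is also $\lambda$-conull, since $\nu_e=m_K*\lambda$. On it,
$$u_x(gg')=u_x(g)\,u_{g^{-1}x}(g').\tag{3.1}$$
Therefore
$$\chi_\lambda(p)=\int\log u_x(p)\,d\lambda(x)$$
is a continuous homomorphism $P\to\mathbb R$. It is trivial on $MN$, and we view it as an element of $\mathfrak a^*$.

**Definition 3.1.** $\mathrm{Ch}(G)$ is the set of all $\chi_\lambda$, where $\lambda$ is an ergodic $P$-invariant probability measure on a $G$-space.

For $z$ central we have $u_{zx}=u_x$. Passing to the quotient of $X$ by the centre shows that $\mathrm{Ch}(G)$ depends only on the Lie algebra.

**Lemma 3.2.** *Let $\lambda$ be $P$-invariant. For $\lambda$-almost every $x$ there is $\chi^x\in\mathrm{Ch}(G)$ such that*
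$$\tfrac1t\log u_x(\exp tH)\longrightarrow\chi^x(H)\qquad\text{for all }H\in\mathfrak a^+.$$
*If $\lambda$ is ergodic, then $\chi^x=\chi_\lambda$.*

*Proof.* Fix $H$. By (3.1) and Birkhoff's theorem, the limit exists almost everywhere and has mean $\chi_\lambda(H)$. By (3.1), (2.2) and the Lipschitz bound, it is a $P$-invariant function. It is therefore constant when $\lambda$ is ergodic. The Lipschitz bound lets us pass from a countable dense set of $H$ to all of $\mathfrak a^+$.

In general, decompose $\lambda$ into ergodic components $\lambda'$. The measures $m_K*\lambda'$ are the ergodic components of $m_K*\lambda$, so they have the same cocycle. The two versions of $u$ thus agree on a $G$-invariant conull set, hence $\lambda'$-almost everywhere. ∎

### 3.2 A formula for the spectrum

**Theorem 3.3.** *For every Furstenberg pair there is $\ell\in\mathfrak a^+$ such that $\kappa(\omega_n)/n\to\ell$ in probability. Moreover $h_I=\chi_I(\ell)$ for all $I$, and*
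$$\mathrm{EntSp}(S,\mu)=\{\chi(\ell):\chi\in\mathrm{Ch}(G)\}.$$

*Proof.* The point $\omega_n^{-1}b$ is independent of $\omega_n$ and has law $\nu_P$. By Lemma 2.2, the sequence
$$d\big(\omega_no,\ r_b(\kappa(\omega_n))\big)\tag{3.2}$$
is tight. Apply Lemma 2.1 to $G/P_I$ with $\gamma=m_I$. By (3.2), it gives $\chi_I(\kappa(\omega_n))/n\to h_I$ in probability. Since the $\chi_I$ span $\mathfrak a^*$, the vector $\ell$ exists and $h_I=\chi_I(\ell)$.

Now take any $S$-equivariant family, and apply Lemma 2.1 with $\gamma=\nu_e$. The law of $(b,x)$ under $\mathbf P$ is equivalent to $J$. Using (3.2) again, we see that
$$\tfrac1n\log u_x\big(r_b(n\ell)\big)\tag{3.3}$$
converges in $J$-probability to the $\mu$-entropy of the ergodic component of $x$.

Suppose the family comes from a $P$-invariant measure $\lambda$ on a $G$-space. Then $J$ is the law of $(kP,kx_0)$, with $(k,x_0)$ distributed as $m_K\otimes\lambda$. Expression (3.3) equals $\frac1n\log u_{x_0}(\exp n\ell)$, which tends to $\chi^{x_0}(\ell)$. This proves the inclusion $\supseteq$ for both kinds of pair, and the inclusion $\subseteq$ when $S=G$.

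Finally, let $S$ be a lattice and $X$ an ergodic system of entropy $h$. Let $\tilde X$ be the quotient of $G\times X$ by the relation $[gs,x]=[g,sx]$, $s\in S$. For every $b$, define
$$\tilde\lambda_b=\int_{G/S}[g,\cdot\,]_*\lambda_{g^{-1}b}\,d(gS).$$
This family is $G$-equivariant, and its cocycle is $\tilde u_{[g,x]}(g')=u_x(g^{-1}g')/u_x(g^{-1})$.

Choose $g$ in a fundamental domain. Under the measure $\tilde J$ of this family, the conditional law of $(g^{-1}b,x)$ given $g$ is equivalent to $J$. By (2.2),
$$\log\tilde u_{[g,x]}\big(r_b(n\ell)\big)=\log u_x\big(r_{g^{-1}b}(n\ell)\big)+O_g(1).$$
So (3.3) for $\tilde X$ converges in probability to $h$. By the preceding paragraph, $h=\chi(\ell)$ for some $\chi\in\mathrm{Ch}(G)$. ∎

In rank one, with simple root $\alpha$, this shows that
$$\mathrm{Ch}(G)=\{\theta Q_\alpha\alpha:\theta\in\Theta(\mathfrak g)\}$$
whichever pair is used to define $\Theta(\mathfrak g)$. This is the first assertion of Theorem 1.2.

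## 4. Computation of the characters

### 4.1 The fibre of a projective factor

Put $K_I=K\cap P_I$, and let $m^I$ be the $K_I$-invariant probability measure on $P_I/P$. Let $\mathfrak a_I=\bigcap_{\beta\in I}\ker\beta$.

**Lemma 4.1.** *Let $\lambda$ be $P$-invariant, let $\pi:X\to G/P_I$ be a $G$-map, and put $\eta=m_{K_I}*\lambda$. Then*
$$v_y(q)=e^{-\chi_I(q)}u_y(q),\qquad q\in P_I,$$
*is a version of $\frac{dq\eta}{d\eta}(y)$. For $\lambda$-almost every $y$, we have $v_y(q\exp Z)=v_y(q)$ for all $q\in P_I$ and $Z\in\mathfrak a_I$.*

*Proof.* The only $P$-invariant probability measure on $G/P_I$ is the point mass at $eP_I$. So $\eta$ is carried by $\pi^{-1}(eP_I)$.

The conditional law of $J$ given $\pi(x)=kP_I$ is the translate by $k$ of $\int\delta_b\otimes\lambda_b\,dm^I(b)$. Since $\sigma_{kx}=k\sigma_x$, it is also the translate by $k$ of $\int\sigma_y\otimes\delta_y\,d\eta(y)$. These two measures therefore coincide. In particular $\sigma_y$ is carried by $P_I/P$ for $\eta$-almost every $y$. This property is $K_I$-invariant, so it also holds $\lambda$-almost everywhere.

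On $P_I/P$, the chain rule for the fibration $G/P\to G/P_I$ gives $\frac{dqm}{dm}=e^{\chi_I(q)}\frac{dqm^I}{dm^I}$. Hence $v_y(q)=\int\frac{dqm^I}{dm^I}\,d\sigma_y$, which is a version of $dq\eta/d\eta$. The last assertion holds because $\exp\mathfrak a_I$ acts trivially on $P_I/P$. ∎

### 4.2 Proof of Theorem 1.2

By Theorem 3.3 and (2.1), it is enough to prove the following.

**Theorem 4.2.**
$$\mathrm{Ch}(G)=\bigcup_{I\subseteq\Delta}\Big\{\chi_I+\sum_{\alpha\in I^\circ}\theta_\alpha Q_\alpha\alpha\ :\ \theta_\alpha\in\Theta(\mathfrak l_\alpha)\Big\}.$$

*Proof of $\subseteq$.* Let $\lambda$ be ergodic, and take $I$ from Theorem 2.3. By Lemma 4.1, $\chi_\lambda-\chi_I$ vanishes on $\mathfrak a_I$. Since $\lambda$ is $P_{\mathsf f(I)}$-invariant, the formula defining $\chi_\lambda$ gives a character of $P_{\mathsf f(I)}$. So $\chi_\lambda-\chi_I$ also vanishes on $H_\beta$ for $\beta\in\mathsf f(I)$. It follows that
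$$\chi_\lambda=\chi_I+\sum_{\alpha\in I^\circ}\theta_\alpha Q_\alpha\alpha$$
for some real numbers $\theta_\alpha$.

Fix $\alpha\in I^\circ$. Let $G_\alpha\subset P_I$ be the connected subgroup with Lie algebra $\mathfrak l_\alpha$. Put $K_\alpha=K\cap G_\alpha$, and let $K'$ be the centraliser of $G_\alpha$ in $K_I$. The group $K_\alpha K'$ is transitive on $P_I/P$. Hence $\eta=m_{K_\alpha}*\lambda'$, where $\lambda'=m_{K'}*\lambda$ is invariant under $P\cap G_\alpha$. By Lemma 4.1, the cocycle attached to $(G_\alpha,\lambda')$ is the restriction of $u$.

Choose $Z\in\mathfrak a_I$ with $H_\alpha+Z\in\mathfrak a^+$. Lemmas 4.1 and 3.2 give, for $\lambda$-almost every $y$,
$$\tfrac1t\log u_y(\exp tH_\alpha)\longrightarrow\chi_\lambda(H_\alpha+Z)-\chi_I(Z)=\theta_\alpha Q_\alpha\alpha(H_\alpha).$$
The left side is unchanged when $y$ is moved by $K'$, so the convergence holds $\lambda'$-almost everywhere. Lemma 3.2, applied to $G_\alpha$, shows that $\theta_\alpha\in\Theta(\mathfrak l_\alpha)$.

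*Proof of $\supseteq$.* For each $\alpha\in I^\circ$, take an ergodic system $(Y_\alpha,\lambda_\alpha)$ for the adjoint group of $\mathfrak l_\alpha$, with character $\theta_\alpha Q_\alpha\alpha$.

Induce it to $\mathrm{Aut}(\mathfrak l_\alpha)$. This replaces it by finitely many equally weighted copies, twisted by isometries that fix the geodesic $\exp(\mathbb RH_\alpha)o$ pointwise. The new measure, still called $\lambda_\alpha$, is invariant under the stabiliser in $\mathrm{Aut}(\mathfrak l_\alpha)$ of the base boundary point. Almost every point still has exponent $\theta_\alpha Q_\alpha\alpha$ in Lemma 3.2.

Each $\mathfrak l_\alpha$, $\alpha\in I^\circ$, is an ideal of the Levi subalgebra of $P_I$. So $P_I$ acts on $Y=\prod Y_\alpha$ through $\prod\mathrm{Aut}(\mathfrak l_\alpha)$. The measure $\lambda=\bigotimes\lambda_\alpha$ is $P$-invariant, and $\eta=\bigotimes m_{K_\alpha}*\lambda_\alpha$.

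Regard $Y$ as the fibre over $eP_I$ in $G\times_{P_I}Y$. Lemma 4.1 gives, for $\eta$-almost every $y$,
$$u_y(q)=e^{\chi_I(q)}\prod_\alpha u_{y_\alpha}(q)\qquad\text{for all }q\in P_I.$$
The set of such $y$ is $K_I$-invariant, hence $\lambda$-conull. Taking $q=\exp tH$ with $H\in\mathfrak a^+$ yields $\chi^y=\chi_I+\sum\theta_\alpha Q_\alpha\alpha$. This form belongs to $\mathrm{Ch}(G)$ by Lemma 3.2. ∎

---

**Part II: Gaussian stationary systems**

## 5. Real and complex hyperbolic spaces

### 5.1 The field

Realise the hyperbolic space $\mathbb H$ as the unit ball of $\mathbb R^n$ or $\mathbb C^n$, with $o=0$ and
$$\cosh d(z,w)=\frac{|1-\langle z,w\rangle|}{\sqrt{(1-|z|^2)(1-|w|^2)}}.$$
We write $(\cdot|\cdot)$ for the Gromov product based at $o$. Put $\psi=\log\cosh d$, so that $|\psi-d|\le\log2$. The kernel
$$C(z,w)=\psi(o,z)+\psi(o,w)-\psi(z,w)=-\log|1-\langle z,w\rangle|=\mathrm{Re}\sum_{k\ge1}\frac{\langle z,w\rangle^k}{k}$$
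is positive definite [FH].

Let $Z$ be a centred Gaussian field with covariance $C$. Then $Z(o)=0$ and $\mathbf E(Z(z)-Z(w))^2=2\psi(z,w)\le d(z,w)^2$. So $Z$ has a continuous version, with values in the Polish space
$$X=\{f\in C(\mathbb H):f(o)=0\}.$$
Isometries act linearly on $X$ by $gf=f(g^{-1}\cdot)-f(g^{-1}o)$. The law of $Z$ is invariant, because $\psi$ is.

For $z$ in the closed ball, define $\beta_z\in X$ by $\beta_z(w)=C(w,z)-\psi(o,w)$. For $z\in\mathbb H$ this equals $\psi(o,z)-\psi(w,z)$. For $z=b\in\partial\mathbb H$ it is the Busemann function increasing towards $b$. The map $z\mapsto\beta_z$ is continuous and equivariant.

Fix $s>0$. Let $\gamma_z$ be the law of $Z+s\beta_z$, and put $\gamma=\gamma_o$. Then $g\gamma_z=\gamma_{gz}$. For $z\in\mathbb H$, the measure $\gamma_z$ is the translate of $\gamma$ by $sC(\cdot,z)$. Under $\gamma$, the field $f+s\psi(o,\cdot)$ has the law of $Z$. Since $C(z,z)=2\psi(o,z)$, the Cameron–Martin formula gives
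$$\frac{d\gamma_z}{d\gamma}(f)=\exp\Big(s\big(f(z)+s\psi(o,z)\big)-\frac{s^2}2C(z,z)\Big)=e^{sf(z)}.\tag{5.1}$$
Computing a Gaussian exponential moment also gives, for $p,p',q\in\mathbb H$,
$$\int e^{s(f(p)+f(p')-f(q))}\,d\gamma(f)=e^{s^2(\psi(p,q)+\psi(q,p')-\psi(p,p'))}.\tag{5.2}$$

### 5.2 Absolute continuity

The next statement is a form of Kahane's theorem on subcritical chaos [Kah], phrased through random shifts as in [Sh]. The proof is a truncated second moment argument of the kind used in [Be].

**Proposition 5.1.** *Let $\nu$ be a probability measure on $\partial\mathbb H$. Suppose that, for some $D>s^2$ and $\nu$-almost every $b$,*
$$\lim_{r\to\infty}-\tfrac1r\log\nu\{b':(b|b')\ge r\}=D.$$
*Then $\nu^s=\int\gamma_b\,d\nu(b)$ is absolutely continuous with respect to $\gamma$.*

*Proof.* Choose $\epsilon>0$ and $D'$ with $s(s+\epsilon)<D'<D$. The sets
$$\big\{b:\ \nu\{b':(b|b')\ge r\}\le je^{-D'r}\text{ for all }r\ge0\big\},\qquad j\in\mathbb N,$$
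exhaust a conull set. Replacing $\nu$ by its normalised restriction to one of them, we may assume that
$$\iint e^{s(s+\epsilon)(b|b')}\,d\nu(b)\,d\nu(b')<\infty.\tag{5.3}$$

Let $p_j(b)$ be the point at distance $j$ from $o$ on the ray to $b$. For $R>0$, define
$$E_n(b)=\{f:\ f(p_j(b))\le(s+\epsilon)j+R\text{ for }0\le j\le n\}.$$
We have $\beta_{p_n(b)}(p_j(b))\le j$, and $Z(p_j(b))$ has variance at most $2j$. Therefore
$$\gamma_{p_n(b)}\big(E_n(b)^c\big)\le\delta(R):=\sum_{j\ge1}e^{-(\epsilon j+R)^2/4j},$$
and $\delta(R)\to0$ as $R\to\infty$. Put
$$\phi_n(f)=\int\mathbf 1_{E_n(b)}(f)\,e^{sf(p_n(b))}\,d\nu(b).$$

To bound $\|\phi_n\|_{L^2(\gamma)}$, fix $b,b'$. Let $p=p_n(b)$, $p'=p_n(b')$ and $q=p_j(b)$, where $j=\min(n,\lfloor(b|b')\rfloor)$. By hyperbolicity, $q$ lies within bounded distance of the geodesic $[p,p']$. The right side of (5.2) is thus bounded by a constant $C_s$. Moreover
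$$\mathbf 1_{E_n(b)}(f)\le e^{s((s+\epsilon)j+R-f(q))}.$$
Hence
$$\int\mathbf 1_{E_n(b)}\,e^{sf(p)+sf(p')}\,d\gamma\le C_se^{sR}e^{s(s+\epsilon)(b|b')}.$$
By (5.3), $\|\phi_n\|_{L^2(\gamma)}\le C_R$ for a constant $C_R$ independent of $n$.

The measures $\int\gamma_{p_n(b)}\,d\nu(b)$ converge weakly to $\nu^s$. By (5.1), each is the sum of $\phi_n\gamma$ and a positive measure of mass at most $\delta(R)$. For every open set $U\subseteq X$ we get
$$\nu^s(U)\le C_R\,\gamma(U)^{1/2}+\delta(R).$$
By outer regularity, a $\gamma$-null set has $\nu^s$-measure at most $\delta(R)$. Let $R\to\infty$. ∎

### 5.3 Entropy realisation

*Proof of Theorems 1.3(1) and 1.5.* By Theorem 3.3, it suffices to show that the spectrum is a full interval $[0,h]$ in two situations.

- $S$ is the identity component of the isometry group, and $\mu$ is a bi-$K$-invariant measure with bounded density whose support is a compact neighbourhood of the identity.
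- $(S,\mu)$ is as in Theorem 1.5. The Shannon entropy of $\mu$ is then finite, since orbits grow at most exponentially.

In both situations $\omega_no$ converges to a point $b\in\partial\mathbb H$ whose law $\nu$ is non-atomic. Also $d(o,\omega_no)/n\to l$ for some $l>0$ [Kai].

Let $h$ be the entropy of the Poisson boundary. The limit in Proposition 5.1 exists and equals $h/l$. In the first situation this holds because $\nu=m$ has dimension $Q_\alpha$, and $h=Q_\alpha l$ by Theorem 3.3. In the second it is the exact dimension theorem of Tanaka [Ta, Theorem 1.1].

Let $0<s^2<h/l$. The family $(\gamma_b)$ is equivariant, so $\nu^s$ is stationary. By Proposition 5.1, $\nu^s\ll\gamma$. Under $\mathbf P$ we have $f=Z+s\beta_b$, with $Z$ independent of the walk. By (5.1),
$$\frac1n\log\frac{d\omega_n\gamma}{d\gamma}(f)=\frac sn\,Z(\omega_no)+\frac{s^2}n\,\beta_b(\omega_no).$$

Given the walk, $Z(\omega_no)$ is centred with variance at most $2d(o,\omega_no)$. So the first term tends to $0$ in probability. For the second term,
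$$\beta_b(\omega_no)=d(o,\omega_no)-2\,(\omega_n^{-1}o\,|\,\omega_n^{-1}b).$$
The point $\omega_n^{-1}b$ is independent of $\omega_n$ and has the non-atomic law $\nu$, so this Gromov product is tight. The sum of the two terms therefore converges to $s^2l$.

By Lemma 2.1, $s^2l\in\mathrm{EntSp}(S,\mu)$. These values cover $(0,h)$. The endpoints are attained by the one-point system and the Poisson boundary. ∎

---

**Part III: Hyperbolic groups and the Kazhdan case**

## 6. An interval at the top of the spectrum

We write $\mathsf H$ for Shannon entropy, and $h(\Gamma/\Lambda)$ for the asymptotic entropy of the projected walk on a quotient group.

We use a theorem of Bowen [Bo, Theorem 3.1]; see also [BZ, §5.5]. If $\mu$ is generating with finite Shannon entropy and $\Lambda$ is an ergodic invariant random subgroup, then
$$\lim_n\tfrac1n\,\mathbf E_\Lambda\,\mathsf H(\Lambda\omega_n)=\inf_n\tfrac1n\,\mathbf E_\Lambda\,\mathsf H(\Lambda\omega_n)\ \in\ \mathrm{EntSp}(\Gamma,\mu).\tag{6.1}$$

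### 6.1 Concavity for intersectional random subgroups

The random subgroups below are of the type introduced in [HY]. The concavity argument is a standard one for submodular set functions [CCPV].

**Proposition 6.1.** *Let $\Gamma$ be countable, and let $\mu$ be generating with finite Shannon entropy. Let $\bar\Gamma=\Gamma/\mathcal N$ be an infinite quotient. Let $(\Lambda_i)_{i\in\bar\Gamma}$ be subgroups of $\mathcal N$ with $g\Lambda_ig^{-1}=\Lambda_{\bar gi}$. Suppose that each element of $\mathcal N$ lies in all but finitely many $\Lambda_i$. Then*
$$\Big[h(\bar\Gamma),\ h\Big(\Gamma\Big/\bigcap_i\Lambda_i\Big)\Big]\subseteq\mathrm{EntSp}(\Gamma,\mu).$$

*Proof.* Let $(U_i)$ be independent and uniform in $(0,1)$. For $p\in[0,1]$, put
$$\Lambda^p=\mathcal N\cap\bigcap_{U_i\le p}\Lambda_i.$$
This is a factor of a Bernoulli shift, hence an ergodic invariant random subgroup. Let $\phi_n(p)=\mathbf E_U\,\mathsf H(\Lambda^p\omega_n)$ and $\phi=\lim\phi_n/n$. By (6.1), it suffices to show that $\phi$ is continuous.

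The coset $\Lambda^p\omega_n$ carries the same information as $\mathcal N\omega_n$ together with $(\Lambda_i\omega_n)_{U_i\le p}$. For $p+\delta\le1$, the chain rule and the symmetry of the uniform law give
$$\phi_n(p+\delta)-\phi_n(p)=\mathbf E_U\,\mathsf H\Big((\Lambda_i\omega_n)_{U_i>1-\delta}\ \Big|\ \mathcal N\omega_n,\ (\Lambda_i\omega_n)_{U_i\le p}\Big).$$
The right side is nonnegative and nonincreasing in $p$. So $\phi_n$ and $\phi$ are nondecreasing and concave. In particular $\phi$ is continuous on $(0,1]$.

Almost surely, each element of $\mathcal N$ belongs to $\Lambda^p$ for all small $p$. On any finite subset of $\Gamma$, the partitions into cosets of $\Lambda^p$ and of $\mathcal N$ thus agree for small $p$. Since $\mathsf H(\omega_n)<\infty$, this gives $\phi_n(p)\to\phi_n(0)$ as $p\to0$. Hence $\phi(0^+)\le\inf_n\phi_n(0)/n=\phi(0)$, and $\phi$ is continuous at $0$. ∎

### 6.2 Small cancellation

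Let $\Gamma$ be a torsion-free non-elementary hyperbolic group with a fixed finite generating set. Let $a$ generate a maximal cyclic subgroup. Let $\mathcal N$ be the normal closure of $a^k$, and put $\bar\Gamma=\Gamma/\mathcal N$. For a suitable large $k$, geometric small cancellation theory [DG], [DGO, §5], [Co] provides the following.

- The group $\Gamma$ acts on a geodesic $\delta$-hyperbolic space $\dot Y$, the cone-off, with a point $y_0$ whose stabiliser is $\langle a\rangle$. The groups $t\langle a^k\rangle t^{-1}$, with apices $ty_0$, form a $200\delta$-separated very rotating family.
- The group $\bar\Gamma$ is non-elementary hyperbolic, and acts properly and cocompactly on $\dot Y/\mathcal N$.

We also use the Greendlinger lemma [DGO, Lemma 5.16], valid for any $200\delta$-separated very rotating family. If $g\ne1$ lies in the group generated by the rotation subgroups, then every geodesic $[y,gy]$ passes within $25\delta$ of an apex.

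For $D\subseteq\bar\Gamma$, put $\mathcal N(D)=\langle ta^kt^{-1}:\bar t\in D\rangle$. Paths and distances below are in the Cayley graph of $\bar\Gamma$, unless stated otherwise.

**Lemma 6.2.** *There is a constant $C$ with the following properties. Let $W$ be a word that is trivial in $\bar\Gamma$.*

1. *Let $v\in\Gamma$, and join $\bar v$ by a geodesic to each vertex of the loop labelled $W$ at $\bar v$. If $D$ contains the $C$-neighbourhood of these geodesics, then $vWv^{-1}\in\mathcal N(D)$.*
2. *If $W$ represents a nontrivial element of $\mathcal N(D)$, then $D$ comes within $C\log(2+|W|)$ of the loop labelled $W$ at the identity.*

*Proof.* (1) Geodesics to consecutive vertices fellow travel, so the region between them can be cut into loops of bounded length. This writes $vWv^{-1}$ as a product of elements $v'W'v'^{-1}$. Here $\bar v'$ lies on one of the geodesics, and $W'$ is a word of bounded length that is trivial in $\bar\Gamma$. There are finitely many such $W'$. Each is a product of elements $ta^{\pm k}t^{-1}$ with $t$ of bounded length.

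(2) The apices $ty_0$ with $\bar t\in D$ form a $200\delta$-separated very rotating family for the action of $\mathcal N$. So one of them is within $25\delta$ of a geodesic $[y_0,Wy_0]$ in $\dot Y$.

The word $W$ defines a path of length $O(|W|)$ in $\dot Y$ with the same endpoints. By hyperbolicity, the geodesic lies within $O(\log(2+|W|))$ of this path. So $d(ty_0,vy_0)=O(\log(2+|W|))$ for some prefix $v$ of $W$. Finally, the orbit map $\bar\Gamma\to\dot Y/\mathcal N$ is a quasi-isometry. ∎

### 6.3 Proof of Theorem 1.6

First, $h(\bar\Gamma)<h(\Gamma)$. Otherwise the two Poisson boundaries would coincide [KV], and $a^k$ would act trivially on $\partial\Gamma$ with its non-atomic harmonic measure. But $a^k$ fixes only two boundary points. We will show that the spectrum contains $[h(\bar\Gamma),h(\Gamma)]$.

Let $l>0$ be the drift in $\bar\Gamma$, and let $L$ be the mean word length of an increment in $\Gamma$. Spell each increment as a geodesic word of $\Gamma$. A trajectory then traces an edge path in the Cayley graph of $\bar\Gamma$.

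Fix $0<\epsilon<1/10$, and put $n'=\lfloor(1-4\epsilon)n\rfloor$. Let $\mathcal G_n$ be the event that the following three conditions hold.

- **(a)** The path up to time $n'$ has length at most $2Ln$, and stays within $(1-3\epsilon)ln$ of the identity.
- **(b)** $|\omega_{n'}^{-1}\omega_n|\le5L\epsilon n$ and $|\bar\omega_n|\le(1+\epsilon)ln$.
- **(c)** Every vertex $z$ of the path from time $n$ onwards satisfies $(z|\bar\omega_n)\ge(1-\epsilon)ln$.

The probability of $\mathcal G_n$ tends to $1$. Indeed, almost surely $|\bar\omega_j|=lj+o(j)$ and $\sum_{i\le j}|g_i|=Lj+o(j)$, so $|g_j|=o(j)$. This gives (a) and (b) for large $n$.

For (c), any two vertices on the $j$-th segment have Gromov product at least $lj-o(j)$. For small $\tau>0$, the quantity $e^{-\tau(\cdot|\cdot)}$ satisfies the triangle inequality along chains, up to a fixed factor. Summing a geometric series gives $(z|\bar\omega_n)\ge ln-o(n)$, as in [Kai, §7].

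For $i\in\bar\Gamma$, define
$$\Lambda_i=\mathcal N\big(\{x\in\bar\Gamma:d(x,i)>(1-2\epsilon)ln\}\big),\qquad\Lambda=\bigcap_i\Lambda_i.$$
Every element of $\mathcal N$ is a finite product of conjugates of $a^{\pm k}$, so Proposition 6.1 applies. It remains to show that $h(\Gamma/\Lambda)$ is close to $h(\Gamma)$.

**Claim.** *Let $n$ be large and $j\ge n$. On $\mathcal G_n$, the element $\omega_n$ is determined by $\Lambda\omega_j$, $\bar\omega_n$ and $\omega_{n'}^{-1}\omega_n$.*

*Proof.* Let $\omega,\omega'\in\mathcal G_n$ have the same three data. Let $V,V'$ be the words they read between times $n$ and $j$. Then
$$\omega_j\omega_j'^{-1}=(\omega_nVV'^{-1}\omega_n^{-1})(\omega_n\omega_n'^{-1})\in\Lambda_e.$$

The word $VV'^{-1}$ labels a loop at $\bar\omega_n$, all of whose vertices satisfy (c). Geodesics from $\bar\omega_n$ to these vertices thus stay at distance at least $(1-\epsilon)ln$ from the identity. By Lemma 6.2(1), the first factor lies in $\Lambda_e$. Hence so does the second, which equals $\omega_{n'}\omega_{n'}'^{-1}$.

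By (a), this element is represented by a loop of length at most $4Ln$ that stays within $(1-3\epsilon)ln$ of the identity. For large $n$, Lemma 6.2(2) forces it to be trivial. ∎

The coset $\Lambda\omega_j$ determines $\bar\omega_j$. Fix a geodesic from the identity to $\bar\omega_j$. By (b) and (c), $\bar\omega_n$ lies within $2\epsilon ln+O(1)$ of its point at distance $\lfloor(1-\epsilon)ln\rfloor$ from the identity.

Together with (b) and the Claim, this shows that on $\mathcal G_n$, given $\Lambda\omega_j$, the element $\omega_n$ takes at most $e^{C'\epsilon n}$ values. Here $n$ is large, and $C'$ does not depend on $\epsilon$, $n$ or $j$. Therefore
$$\mathsf H(\omega_n\mid\Lambda\omega_j)\le\log2+C'\epsilon n+\mathbf E\Big[\mathbf 1_{\mathcal G_n^c}\sum_{i\le n}-\log\mu(g_i)\Big].$$
The last term is $o(n)$ by uniform integrability.

The mutual information between $\omega_n$ and $\Lambda\omega_j$ equals $\mathsf H(\Lambda\omega_j)-\mathsf H(\Lambda\omega_{j-n})$. It tends to $n\,h(\Gamma/\Lambda)$ as $j\to\infty$ [KV]. Since $\mathsf H(\omega_n)\ge n\,h(\Gamma)$, we obtain
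$$h(\Gamma/\Lambda)\ge h(\Gamma)-C'\epsilon-o(1).$$
Let $n\to\infty$ and then $\epsilon\to0$. Proposition 6.1 gives $[h(\bar\Gamma),h(\Gamma))\subseteq\mathrm{EntSp}(\Gamma,\mu)$. The Poisson boundary supplies the endpoint. ∎

## 7. Groups with a Kazhdan Levi factor

### 7.1 Proof of Theorem 1.3(2)

Let $G$ be the adjoint group of $\mathfrak l$. It has a torsion-free cocompact lattice $\Gamma$, which is a non-elementary hyperbolic group. Discretising Brownian motion gives a fully supported measure on $\Gamma$, with finite first moment and Poisson boundary $(G/P,m)$ [BL]. Theorem 1.6 applied to this Furstenberg pair gives $[\theta_0,1]\subseteq\Theta(\mathfrak l)$.

For the gap we adapt Ledrappier's inequality between entropy and the bottom of the spectrum [Le]. Normalise the metric by $\|H\|=|\alpha(H)|$, and let $\nabla^2$ be the Laplacian. Then $Q=Q_\alpha$ equals $4n+2$ for $\mathfrak{sp}(n,1)$ and $22$ for $\mathfrak f_{4(-20)}$.

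By Kostant's classification [Ko], every nonconstant positive definite spherical function $\varphi$ satisfies $-\nabla^2\varphi=\zeta\varphi$ with $\zeta\ge\zeta_0$. Here $\zeta_0=8n$ and $\zeta_0=96$ respectively.

Let $\lambda$ be ergodic with $\chi_\lambda=\theta Q\alpha$ and $\theta\ne0$. Put $\nu=m_K*\lambda$. Since $P$ is transitive on $G/K$,
$$\int\log u_x\,d\lambda(x)=\theta Q\beta,$$
where $\beta$ is the Busemann function increasing towards $eP$. We have $\nabla^2\beta=-Q$ and $\nabla^2\log u_x=-|\nabla\log u_x|^2$. Derivatives of $u_x$ are locally bounded uniformly in $x$, so we may differentiate under the integral. As $K$ fixes $o$, this gives
$$\int|\nabla\log u_x(o)|^2\,d\nu(x)=\int|\nabla\log u_x(o)|^2\,d\lambda(x)=\theta Q^2.$$

The function $\Phi=\int u_x^{1/2}\,d\nu(x)$ is the matrix coefficient of the constant vector in the Koopman representation of $(X,\nu)$. It satisfies $-\nabla^2\Phi(o)=\theta Q^2/4$.

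This representation has no nonzero invariant vector. Such a vector would give an invariant probability measure absolutely continuous with respect to $\nu$. By ergodicity it would equal $\nu$, forcing $\theta=0$.

So $\Phi$ is an average of nonconstant positive definite spherical functions. Fatou's lemma, applied to $(1-\Phi(z))/d(o,z)^2$ as $z\to o$, gives $-\nabla^2\Phi(o)\ge\zeta_0$. Hence $\theta\ge4\zeta_0/Q^2=c$. ∎

### 7.2 Proof of Theorem 1.4

The algebra $\mathfrak l_\alpha$ is as in Theorem 1.3(2) exactly when $\dim\mathfrak g_{2\alpha}\in\{3,7\}$. By the classification of restricted root systems, such a simple root exists exactly when $G$ has one of the excluded factors. If there is none, every $\Theta(\mathfrak l_\alpha)$ equals $[0,1]$. Then (1.1) follows from Theorem 1.2 and (2.1).

Conversely, let $\alpha$ be such a root, and let $c$ be the constant of $\mathfrak l_\alpha$. Define $H_0\in\mathfrak a^+$ by $\alpha(H_0)=1$ and $\beta(H_0)=0$ for the other simple roots. For $\chi$ as in Theorem 4.2, the number $\chi(H_0)-\chi_{\{\alpha\}}(H_0)$

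- equals $Q_\alpha$ if $\alpha\notin I$;
- equals $\theta_\alpha Q_\alpha$ if $\alpha\in I^\circ$;
- is at most $0$ if $\alpha\in\mathsf f(I)$.

So it never lies in $(0,cQ_\alpha)$. Put $\chi_*=\chi_{\{\alpha\}}+\frac c2Q_\alpha\alpha$. The set $\mathrm{Ch}(G)$ is bounded. Hence, for $H$ near $H_0$, no $\chi\in\mathrm{Ch}(G)$ satisfies $\chi(H)=\chi_*(H)$.

Let $\mu_0$ be bi-$K$-invariant with bounded density, its support a compact neighbourhood of the identity. Put
$$\mu_t=\tfrac12\mu_0+\tfrac12\,m_K*\delta_{\exp tH_0}*\mu_0.$$
Then $(G,\mu_t)$ is a Furstenberg pair with harmonic measure $m$. Let $\ell_t$ be its vector from Theorem 3.3. By Lemma 2.2 and the Lipschitz bound, as $g\to\infty$,
$$\int\log\frac{dgm_I}{dm_I}\,d(gm_I)=\chi_I(\kappa(g))+o(\|\kappa(g)\|).$$
Integrating against $\mu_t$ gives $\chi_I(\ell_t)=\frac t2\chi_I(H_0)+o(t)$ for every $I$. So $2\ell_t/t\to H_0$.

For large $t$, the value $\chi_*(\ell_t)$ lies in $[h_{\{\alpha\}},h_\emptyset]$, which is one of the intervals in (1.1). By Theorem 3.3, it is not in the spectrum. ∎
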